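\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\HL}{C_{\mathrm{HL}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Sec}{\operatorname{Sec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
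\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Conically singular special Lagrangians]{Examples of conically singular special Lagrangians in compact Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct compact special Lagrangians with a singularity modelled on the Harvey--Lawson $T^2$-cone in compact Ricci-flat threefolds of holonomy $\mathrm{SU}(3)$. On one such threefold they exist for an open set of Ricci-flat metrics, and every area-minimizing cycle in their homology class has the same singularity. The local model lies in the affine smoothing given by the Minkowski sum of a unimodular triangle and a primitive segment. The triangle produces the cone point, and the segment closes the special Lagrangian up and prevents the cone point from being smoothed.
\end{abstract}

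\section{Introduction}

\subsection{Overview}
Special Lagrangians minimize area in their homology classes \cite{HL82}, and any attempt to count them, or to fibre a Calabi--Yau manifold by them, has to deal with singular ones. The basic singularity in dimension three is the \emph{Harvey--Lawson cone}
\[
\HL=\{x\in\C^3 : |x_1|=|x_2|=|x_3|,\ x_1x_2x_3\in\R_{\geq0}\},
\]
whose link is a torus. It is central to Joyce's counting proposal \cite{Joy02} and to his theory of compact special Lagrangians with conical singularities \cite{Joy04a,Joy04b,Joy03}.

That theory is set in almost Calabi--Yau manifolds, where the K\"ahler metric may be chosen freely. Examples are much harder to find for the Ricci-flat metric of a compact manifold. Real loci, the vanishing spheres of Hein--Sun \cite{HS17}, and the gluing construction of Chiu--Lin \cite{CL24} give smooth special Lagrangians. Unions of subtori in $T^6$, and products of singular curves in a K3 surface with a circle, have tangent cones that are unions of planes. The cone $\HL$ does occur in the fibrations of Gross \cite{Gro01} and Goldstein \cite{Gol01}, but these need a torus of isometries, which a compact manifold of holonomy $\mathrm{SU}(3)$ never has. To our knowledge, the following existence question has remained open.

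\begin{quote}
\emph{Does a compact Calabi--Yau threefold, with its Ricci-flat metric, ever contain a compact special Lagrangian with an isolated conical singularity whose cone is not a union of planes?}
\end{quote}

\subsection{Main results}
We answer this question affirmatively, and show that the singularity cannot be avoided by choosing the Ricci-flat metric generically.

Call a compact special Lagrangian \emph{of Harvey--Lawson type} if it has exactly one singular point, this point is a conical singularity modelled on $\HL$, and its smooth part is diffeomorphic to $S^1\times\R^2$. Topologically, it is a solid torus with its boundary coned off. The phase of the holomorphic volume form is always chosen to suit the homology class in question.

\begin{mtheorem}[Singular special Lagrangians for an open set of metrics]\label{thmA}
There exist a simply connected projective Calabi--Yau threefold $X$ with $b_2(X)=1$, a class $\alpha\in H_3(X,\Z)$, and a non-empty open subset $\mathcal U$ of the space of Ricci-flat metrics on $X$ with the following properties. Every $g\in\mathcal U$ has holonomy $\mathrm{SU}(3)$, and with respect to $g$:
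\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\alpha$ is represented by a special Lagrangian of Harvey--Lawson type;
\item every area-minimizing integral cycle in $\alpha$ is a special Lagrangian of Harvey--Lawson type, with multiplicity one.
\end{enumerate}
In particular, $\alpha$ contains no smooth immersed special Lagrangian.
\end{mtheorem}

The starting point is the method of Conlon--Nghiem \cite{CN25}. They generate smoothable toric Calabi--Yau cones by adding to a toric diagram a primitive lattice segment that is parallel to none of its edges, and they read off the smoothing from the Minkowski summands using Altmann's theory \cite{Alt97}. Their purpose is to find complete Calabi--Yau metrics with irregular asymptotic cones. We use the summands to build a calibrated cycle instead.

Let $\Tcal\subset\R^2$ be a unimodular lattice triangle and let $\Lcal$ be a primitive lattice segment parallel to no edge of $\Tcal$. Let $C$ be the toric cone with diagram $\Pcal=\Tcal+\Lcal$. These cones include the Cho--Futaki--Ono pentagons studied in \cite[Section 5]{CN25}.

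\begin{mtheorem}[Generating singular special Lagrangians]\label{thmB}
Let $(X_t)_{t\in\D}$ be a transverse smoothing of a projective Calabi--Yau threefold whose only singularity is the apex of $C$ (Definition \ref{d:smoothing}). Let $\omega_t$ be the Ricci-flat K\"ahler form on $X_t$ in the hyperplane class. For every small $t\neq0$, there is a class $\alpha_t\in H_3(X_t,\Z)$ for which \textnormal{(a)} and \textnormal{(b)} of Theorem \ref{thmA} hold. They continue to hold for all nearby members of any smooth family of Calabi--Yau deformations of $(X_t,\omega_t)$ whose K\"ahler classes are proportional to $[\omega_t]$.
\end{mtheorem}

The proof proceeds as follows.
\begin{enumerate}
\item The affine smoothing $W$ of $C$ fibres over $\C$ with one special fibre for each summand. Over the interval joining these two fibres we find a family of tori that collapses to a point at $\Tcal$ and to a circle at $\Lcal$. It sweeps out a special Lagrangian $N$ of Harvey--Lawson type.
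\item The rescaled metrics $\omega_t$ converge to a $T^2$-invariant Calabi--Yau metric on $W$. The symmetry that $X_t$ lacks thus appears in the limit.
\item The K\"ahler class of $X_t$ is trivial on the part of $X_t$ modelled on $W$. Joyce's deformation theory therefore carries $N$ into $X_t$.
\item A smoothing of the cone point is compatible with this triviality only if $\Lcal$ is parallel to an edge of $\Tcal$. This gives (b).
\end{enumerate}

Step (1) applies the reduction of \cite{Gro01,Gol01}, and $N$ is a compact piece of one of the singular fibres considered there. Step (2) follows the gluing scheme of \cite{Spo14,BR15} and of \cite{HS17}, where it is used for nodes. Step (4) combines Joyce's cohomological constraint on desingularizations \cite{Joy03} with Imagi's classification of bubbles \cite{Ima17}. The threefold of Theorem \ref{thmA} is obtained by Kapustka's method of contracting a del Pezzo surface \cite{Kap09}.

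\subsection{Outline of paper}
Section \ref{s:sl} records what we need about special Lagrangians. Section \ref{s:model} constructs the local model, and Section \ref{s:glue} shows that it arises as a limit of compact Calabi--Yau threefolds. Theorem \ref{thmB} is proved in Section \ref{s:B} and Theorem \ref{thmA} in Section \ref{s:A}.

\subsection{Summary of notation}
\begin{itemize}
\item $dd^c=\frac i2\partial\bar\partial$, and $\Delta w=\operatorname{tr}_\omega dd^cw$.
\item $\vol_\Omega=\frac{3i}{4}\Omega\wedge\overline\Omega$ for a holomorphic $3$-form $\Omega$.
\item $s:\Wcal\to\C$ is Altmann's family, with fibres $W_s$. We have $W_0=C$, and we write $W=W_1$.
\item $A$ denotes a positive constant that may change from line to line.
\end{itemize}

\section{Special Lagrangians with conical singularities}\label{s:sl}

This section fixes our terminology and states the results of Joyce and Imagi that we use.

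An \emph{almost Calabi--Yau structure} $(J,\omega,\Omega)$ on a $6$-manifold consists of a K\"ahler structure and a nowhere vanishing holomorphic $3$-form. It is \emph{Calabi--Yau} if $\omega^3=\vol_\Omega$. A $3$-dimensional submanifold is \emph{special Lagrangian} if $\omega$ and $\Im\Omega$ vanish on it. In the Calabi--Yau case, a \emph{special Lagrangian cycle} is a locally integral current without boundary that is calibrated by $\Re\Omega$. We use the compactness theorem, the monotonicity formula, and Allard's theorem as in \cite{Sim83}.

A point $x$ of a special Lagrangian $N$ is a \emph{conical singularity modelled on $\HL$} if, in a Darboux chart centred at $x$ that is unitary at $x$, the set $N$ is parametrized by a map $\psi$ on $\HL$ with $|\nabla^j(\psi-\mathrm{id})|=O(|\cdot|^{a-j})$ for $j=0,1$ and some $a>1$. The cone $\HL$ is stable in Joyce's sense \cite[\S3]{Joy04b}, so his deformation theory is unobstructed.

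\begin{theorem}[{\cite[\S7]{Joy04b}}]\label{t:joyce}
Let $N$ be a special Lagrangian of Harvey--Lawson type in an almost Calabi--Yau threefold. Let $(J^\tau,\omega^\tau,\Omega^\tau)$ be a smooth family of deformations of the ambient structure, with $\tau$ near $0\in\R^d$. Suppose that $[\omega^\tau]$ vanishes on $H_2(N,\R)$ and that $\int_N\Im\Omega^\tau=0$. Then for small $\tau$, the cycle $N$ deforms to a homologous special Lagrangian of Harvey--Lawson type for $(J^\tau,\omega^\tau,\Omega^\tau)$.
\end{theorem}

Joyce's standing convention is that the ambient manifold is compact. The proof of Theorem \ref{t:joyce} takes place in an arbitrarily small neighbourhood of $N$, and we shall also apply it to such neighbourhoods.

Unitary images of $\HL$ will be called \emph{Harvey--Lawson cones}. The cone $\HL$ has the smoothings \cite{HL82}
\[
L^a_j=\{|x_j|^2-a=|x_k|^2=|x_l|^2,\ x_1x_2x_3\in\R_{\geq0}\},\qquad a>0,\quad \{j,k,l\}=\{1,2,3\}.
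\]

\begin{theorem}\label{t:cone}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{(\cite[\S3]{Joy04b})} The cone $\HL$ is rigid: its infinitesimal deformations as a special Lagrangian cone come from $\mathfrak{su}(3)$. Hence a special Lagrangian cone whose link is smoothly close to that of $\HL$ is a Harvey--Lawson cone.
\item \textnormal{(\cite[\S6]{Joy04a})} If a special Lagrangian cycle has a multiplicity-one Harvey--Lawson cone as a tangent cone at $x$, then $x$ is a conical singularity modelled on $\HL$.
\item \textnormal{(\cite{Ima17})} A special Lagrangian cycle in $\C^3$ that has $\HL$, with multiplicity one, as a tangent cone at infinity is a translate of $\HL$ or of some $L^a_j$.
\end{enumerate}
\end{theorem}

The first homology of the link of $\HL$ is $\{n\in\Z^3:n_1+n_2+n_3=0\}$. We call $n$ \emph{generic} if no $n_j$ vanishes. The three lines $\{n_j=0\}$ are spanned by the shortest closed geodesics of the link, so genericity is intrinsic to a Harvey--Lawson cone. The period of the Liouville form $\frac12\sum|x_i|^2\,d\arg x_i$ over the class $n$ in $L^a_j$ is $\pi an_j$. This gives:

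\begin{lemma}\label{l:flux}
On a translate of $L_j^a$, every generic class has non-zero Liouville period.
\end{lemma}

\section{Affine smoothings of Minkowski sums}\label{s:model}

We describe the smoothing of $C$ in Section \ref{ss:family} and its Calabi--Yau metric in Section \ref{ss:metric}. In Section \ref{ss:N} we find its unique compact special Lagrangian cycle.

\subsection{Altmann's family}\label{ss:family}
Since $\Lcal$ is parallel to no edge of $\Tcal$, the polygon $\Pcal$ is a pentagon with primitive edges \cite[Section 4]{CN25}. Thus $C$ has an isolated Gorenstein singularity. By \cite{FOW}, it carries a toric Calabi--Yau cone metric $\omega_C=dd^cr^2$, whose Reeb field is $(3v,3)$ for some $v$ in the interior of $\Pcal$.

The only non-trivial lattice Minkowski decomposition of $\Pcal$ is $\Tcal+\Lcal$. By \cite{Alt97}, the reduced versal base of $C$ is therefore a line, and the family over it is
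\[
s=z_0-z_1:\Wcal\to\C .
\]
Here $\Wcal$ is the affine toric fourfold of the cone spanned by $\Tcal\times\{(1,0)\}$ and $\Lcal\times\{(0,1)\}$ in $\R^2\oplus\R^2$, and $w_1,w_2,z_0,z_1$ are the coordinate characters.

The torus $T^3$ of $C$ acts on $\Wcal$ through $(a,h)\mapsto(a,h,h)$. The subtorus $T^2=\{h=0\}$ preserves each fibre $W_s$. The vector $(3v,3,3)$ lies in the interior of the cone of $\Wcal$. Hence the homotheties of $C$ extend to a contracting action $(\Lambda_a)_{a>0}$ on $\Wcal$, with $s\circ\Lambda_a=a^3s$. The fibres carry the holomorphic volume forms
\[
\Upsilon_s=c_0\,dz_0\wedge d\log w_1\wedge d\log w_2,
\]
which have weight $3$ under $\Lambda_a$. We choose $c_0>0$ so that $\omega_C^3=\vol_{\Upsilon_0}$, and write $\Omega_W=\Upsilon_1$ and $z=z_0|_W$.

The open sets $\{z_1\ne0\}$ and $\{z_0\neq0\}$ of $\Wcal$ are the toric charts of the faces over $\Tcal$ and $\Lcal$. They give two $T^2$-equivariant charts that cover $W$.
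\begin{itemize}
\item The set $\{z\neq1\}$ is open in $\C^3$. Here $z=x_1x_2x_3$, the form $\Omega_W$ is $\pm c_0\,dx_1\wedge dx_2\wedge dx_3$, and $T^2$ is the diagonal torus of $\mathrm{SU}(3)$. The stabilizers of the three axes are the circles generated by the edge directions of $\Tcal$.
\item The set $\{z\neq0\}$ is open in $\C^2\times\C^*$. Here $z-1=y_1y_2$. The circle generated by the direction $e$ of $\Lcal$ acts with weights $(1,-1,0)$, and a complementary circle rotates $y_3$.
\end{itemize}
So $W$ is smooth, and so is $\Wcal\setminus\{0\}$. The torus $T^2$ acts freely on $W$ away from the three axes and the curve $\{y_1=y_2=0\}$. In the notation of Section \ref{s:sl}, the hypothesis on $\Lcal$ says exactly that \emph{$e$ is generic}.

\subsection{The Calabi--Yau metric}\label{ss:metric}
As in \cite{Sze19}, extend $r$ to a smooth $T^3$-invariant function $R>0$ on $\Wcal\setminus\{0\}$ with $R\circ\Lambda_a=aR$. We write $F=O(R^b)$ if the functions $a^{-b}F\circ\Lambda_a$ are uniformly bounded in every $C^k$ on the part of $\{\frac12\leq R\leq2\}$ where they are defined. The map $s$ is a submersion along $C\setminus\{0\}$. Rescaling and Taylor's theorem therefore show that, for small $c>0$,
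\begin{equation}\label{e:taylor}
F=O(1)\text{ on }\{|s|\leq cR^3\}\ \text{ and }\ F|_C=0\quad\Longrightarrow\quad F|_{W_s}=O(|s|R^{-3}).
\end{equation}

\begin{prop}\label{p:ac}
There is a smooth $T^2$-invariant function $\phi$ on $W$, with $\phi=R^2+O(R^{-1})$ at infinity, such that $\omega_W=dd^c\phi$ is K\"ahler and $\omega_W^3=\vol_{\Omega_W}$.
\end{prop}

This is a case of \cite{CH24}. We recall the argument in order to obtain the stated form of $\phi$.

\begin{proof}
By \eqref{e:taylor}, outside a compact set of $W$ the form $dd^cR^2$ is an asymptotically conical K\"ahler metric with Ricci potential $O(R^{-3})$. Compose $R^2$ with a convex smoothing of $\max(\cdot,a)$, where $a$ is large. Then add a small multiple of a cut-off of an invariant strictly plurisubharmonic function. The result is an invariant K\"ahler potential on $W$ that equals $R^2$ at infinity.

By \cite[Theorem 2.1]{CH13}, an asymptotically conical K\"ahler threefold whose Ricci potential is $O(R^b)$, with $-6<b<-2$, has a unique correction of order $O(R^{b+2})$ that solves the Calabi--Yau equation. Take $b=-3$. Uniqueness makes the correction invariant.
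\end{proof}

\subsection{The special Lagrangian}\label{ss:N}
Let $\mu:W\to(\R^2)^*$ be the moment map of $T^2$ defined by $\phi$. Up to a constant factor, it is the gradient of $\phi$ along the imaginary directions of the orbits of $(\C^*)^2$. In particular,
\begin{equation}\label{e:mu}
\langle\mu(y),K\rangle=0\quad\text{whenever $K$ lies in the Lie algebra of the stabilizer of $y$.}
\end{equation}

\begin{prop}\label{p:N}
The set $N=\{\mu=0,\ z\in[0,1]\}$ is a special Lagrangian of Harvey--Lawson type in $(W,\omega_W,\Omega_W)$. The meridian of its smooth part is generic.
\end{prop}

\begin{proof}
In logarithmic coordinates on a complex orbit, $\phi$ is strictly convex modulo the stabilizer. On a non-closed orbit, some one-parameter subgroup has a limit. Then $\phi$ is strictly monotone along this subgroup, so $\mu\neq0$. Each fibre of $z$ contains exactly one closed orbit, on which $\phi$ is proper.

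It follows that $\mu^{-1}(0)$ meets each fibre of $z$ in one $T^2$-orbit, namely the set where $\phi$ attains its minimum on that fibre. These minimum values are bounded for $z\in[0,1]$, so $N$ is compact. Over $(0,1)$ the minima are non-degenerate, so $N$ is a smooth $T^2$-bundle there.

The tangent space of this part is spanned by the generators $K_1,K_2$ of $T^2$ and a vector $u$ with $d\mu(u)=0$ and $dz(u)\in\R$. It is Lagrangian, and $\Omega_W(u,K_1,K_2)=-c_0\,dz(u)$ is real. Hence $N$ is special Lagrangian.

\emph{The end $z=0$.} Write $x_j=\tau e^{a_j+i\vartheta_j}$ with $\sum a_j=\sum\vartheta_j=0$, so that $z=\tau^3$. The only invariant monomials of degree one or two are the $|x_j|^2$. Thus
\[
\phi=\phi(0)+\tau^2\phi_1(a,\tau),\qquad \phi_1(a,0)=\textstyle\sum_j A_je^{2a_j},\qquad A_j>0,
\]
with $\phi_1$ smooth. The function $\phi_1(\cdot,0)$ has a non-degenerate minimum at the point where its three terms are equal. By the implicit function theorem, $N$ is given near $0$ by a function $a=a(\tau)$ that is smooth up to $\tau=0$. In the coordinates $\sqrt{A_j}x_j$, which are unitary at $0$, this is a perturbation of $\HL$ of order $\tau^2$. Passing to a Darboux chart changes it by another term of order $\tau^2$.

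\emph{The end $z=1$.} Write $(y_1,y_2,y_3)=(e^a\zeta,-e^{-a}\bar\zeta,e^{b+i\vartheta})$ with $\zeta\in\C$, so that $z=1-|\zeta|^2$. By invariance,
\[
\phi=\phi_0(b)+|\zeta|^2\phi_1(a,b,|\zeta|^2),\qquad \phi_1(a,b,0)=A_1(b)e^{2a}+A_2(b)e^{-2a}+A_3(b),
\]
with $\phi_1$ smooth and $A_1,A_2,\phi_0''>0$. For $\zeta\ne0$, the condition $\mu=0$ reads
\[
\partial_a\phi_1=0,\qquad \phi_0'+|\zeta|^2\partial_b\phi_1=0.
\]
This system is non-degenerate in $(a,b)$ at $\zeta=0$. So $a$ and $b$ are smooth functions of $|\zeta|^2$, and $(\zeta,\vartheta)$ are smooth coordinates on $N$.

Consequently $N\setminus\{0\}\cong S^1\times\R^2$. Its meridian is the class $e$, which is generic.
\end{proof}

\begin{prop}\label{p:unique}
Every compactly supported cycle $S$ in $W$ that is calibrated by $\Re\Omega_W$ is a multiple of $N$.
\end{prop}

\begin{proof}
Let $K$ be a generator of $T^2$ and set $\mu_K=\langle\mu,K\rangle$, so that $\nabla\mu_K=\pm JK$. Since $K$ preserves $\omega_W$ and $\Omega_W$, the endomorphism $\nabla(JK)$ is Hermitian and trace-free. Its trace on any Lagrangian plane therefore vanishes. The first variation formula for the field $\mu_K\nabla\mu_K$ now gives $\int_S|\nabla^S\mu_K|^2=0$. So $K$ is tangent to $S$ almost everywhere.

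On the free locus, the only special Lagrangian plane containing $K_1$ and $K_2$ is the kernel of $d(\mu,\Im z)$. Thus $S$ is tangent to the foliation by level sets of $(\mu,\Im z)$. Having no boundary, $S$ is invariant under flows along the leaves. Its support therefore meets the free locus in a union of leaves.

On such a leaf, $\Re z$ has no critical point. The support is compact, so both the infimum and the supremum of $\Re z$ on the leaf are attained at non-free points. One of these lies over $z=0$ and the other over $z=1$. Hence $\Im z=0$ on the leaf. By \eqref{e:mu}, the value of $\mu$ on the leaf annihilates both $e$ and an edge direction of $\Tcal$, so it is zero.

The non-free locus has real dimension two, and it follows that $S$ is supported in $N$. The constancy theorem completes the proof.
\end{proof}

\section{Degenerations of compact Calabi--Yau threefolds}\label{s:glue}

The aim of this section is to prove Theorem \ref{t:bubble}, which identifies $(W,\omega_W)$ with a rescaled limit of compact Ricci-flat metrics. We fix coordinates in Section \ref{ss:set} and carry out the gluing in Section \ref{ss:gluing}.

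\subsection{Set-up}\label{ss:set}

\begin{definition}\label{d:smoothing}
A \emph{transverse smoothing} is a flat family $\Xcal\subset\Pbb^m\times\D$ of connected threefolds $X_t$, with trivial relative canonical sheaf, such that:
\begin{itemize}
\item $X_0$ has a single singular point $p$, and $(X_0,p)$ is biholomorphic to $(C,0)$;
\item the induced deformation of this germ has non-zero Kodaira--Spencer class.
\end{itemize}
\end{definition}

Let $\theta$ be the Fubini--Study form. Let $\omega_0=\theta+dd^c\varphi_0$ be the singular Ricci-flat metric on $X_0$, with $\varphi_0$ bounded \cite{EGZ}.

\begin{theorem}[\cite{HS17,CS23,Zha24}]\label{t:conical}
The biholomorphism $(X_0,p)\cong(C,0)$ can be chosen so that, for some $\lambda>0$,
\[
|\nabla^j(\omega_0-\omega_C)|=O(r^{\lambda-j})\quad\text{for all $j\geq0$, as $r\to0$.}
\]
\end{theorem}

Hein--Sun \cite{HS17} proved this for strongly regular cones. For our cones, the metric tangent cone at $p$ is $C$ by \cite{DS17,LWX}, and the statement follows from the results of Chiu--Sz\'ekelyhidi \cite{CS23} or of Zhang \cite{Zha24}.

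We need a version for potentials. Near $p$, write $\theta=dd^c\psi$ with $\psi$ smooth on $\Xcal$. Decrease $\lambda$ so that no homogeneous harmonic function on $C$ has degree in $(2,2+\lambda]$. The function $\psi+\varphi_0-r^2$ is bounded and has Laplacian $O(r^\lambda)$. It therefore equals $h+u$, where $u=O(r^{2+\lambda})$ and $h$ is a finite sum of homogeneous harmonic functions of degree at most $2$.

Since $dd^ch=O(r^\lambda)$, homogeneity forces $dd^ch=0$. The link has $b_1=0$ and $C$ is normal, so $h$ is the real part of a holomorphic function. Extending this function to $\Xcal$ and absorbing it into $\psi$, we arrange that
\begin{equation}\label{e:pot}
\psi+\varphi_0=r^2+u,\qquad u=O(r^{2+\lambda})\qquad\text{on $X_0$ near $p$.}
\end{equation}

By versality, the chosen biholomorphism extends to an identification of $(\Xcal,p)$ with the pullback of $\Wcal$ by a map $s=\sigma(t)$. Transversality means that $\sigma'(0)\neq0$. After reparametrizing, we may thus assume that $\Xcal=\Wcal$ and $t=s$ near $p$.

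Let $\Omega^X_t$ be a relative holomorphic volume form with $\omega_0^3=\vol_{\Omega^X_0}$. Near $p$ we have $\Omega^X_t=e^{\gamma}\Upsilon_t$ with $\gamma$ holomorphic on $\Wcal$. By \eqref{e:pot}, $\Re\gamma(0)=0$. Changing the phase and decreasing $\lambda$, we may assume that $\gamma=O(R^\lambda)$.

Set $\epsilon=|t|^{1/3}$. Composing $\Lambda_\epsilon$ with an element of $T^3$ gives an isomorphism $\kappa_t:W\to W_t$ with $R\circ\kappa_t=\epsilon R$ and $\kappa_t^*\Upsilon_t=t\Omega_W$. For small $t$, it embeds any given compact subset of $W$ into $X_t$.

Finally, let $\varrho$ be a smooth positive function on $\Xcal\setminus\{p\}$ that equals $R$ near $p$. Then $\epsilon/A\leq\varrho\leq A$ on $X_t$.

\subsection{Gluing}\label{ss:gluing}

\begin{theorem}\label{t:bubble}
There are constants $c_t\to0$ such that $(\omega_t,\Omega_t:=e^{c_t/2}\Omega^X_t)$ is Calabi--Yau and
\[
\epsilon^{-2}\kappa_t^*\omega_t=\omega_W+dd^cw_t,\qquad t^{-1}\kappa_t^*\Omega_t=e^{\gamma_t}\Omega_W,
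\]
where $w_t\to0$ and $\gamma_t\to0$ in $C^\infty_{\mathrm{loc}}(W)$. Moreover, at every $y\in X_t$, the metric $\omega_t$ has uniformly bounded geometry at scale $\varrho(y)$.
\end{theorem}

\begin{proof}
\emph{Step 1: An approximate solution.} Extend $u$ to a function $\tilde u=O(R^{2+\lambda})$ on $\Wcal\setminus\{0\}$ near $0$, using a $\Lambda$-equivariant retraction onto $C\setminus\{0\}$ and a cut-off in $|s|R^{-3}$. By \eqref{e:pot} and a partition of unity, $\varphi_0$ extends to a smooth function $\varphi$ on $\Xcal\setminus\{p\}$ with $\psi+\varphi=R^2+\tilde u$ near $p$. On $W_t$, set
\[
\phi_t=\epsilon^2\phi\circ\kappa_t^{-1}=R^2+O(\epsilon^3R^{-1}).
\]
Fix $\nu$ with $5/(5+2\lambda)<\nu<1$, and let $\rho=\epsilon^\nu$. Let $\chi$ be a cut-off function of $R/\rho$, equal to $1$ for $R\leq\rho$ and to $0$ for $R\geq2\rho$. Define
\[
\tilde\omega_t=\begin{cases}dd^c\big(\chi\phi_t+(1-\chi)(R^2+\tilde u)\big)&\text{near $p$},\\ \theta+dd^c\varphi&\text{elsewhere}.\end{cases}
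\]
For small $t$ this is a K\"ahler form in $[\theta]$. It has uniformly bounded geometry at scale $\varrho$.

Let $f_t=\log(\vol_{\Omega^X_t}/\tilde\omega_t^3)$. On $\{R\leq\rho\}$ we have $f_t=2\Re\gamma$. On the remaining regions we apply \eqref{e:taylor} near $p$, and smoothness in $t$ away from $p$. With all derivatives, we find
\[
f_t=\begin{cases}O(\varrho^\lambda),&\varrho\leq\rho,\\ O(\rho^\lambda+\epsilon^3\rho^{-3}),&\rho\leq\varrho\leq2\rho,\\ O(\epsilon^3\varrho^{-3}),&\varrho\geq2\rho.\end{cases}
\]
Let $\|\cdot\|_{k,b}$ be the supremum over $y\in X_t$ of $\varrho(y)^{-b}$ times the $C^{k,1/2}$-norm on a small ball about $y$ in the metric $\varrho(y)^{-2}\tilde\omega_t$. By the choice of $\nu$, there is $\eta>0$ with
\begin{equation}\label{e:err}
\|f_t\|_{0,-5/2}\leq A\big(\rho^{5/2+\lambda}+\epsilon^3\rho^{-1/2}\big)\leq A\epsilon^{5/2+\eta}.
\end{equation}

\emph{Step 2: The linear estimate.} We claim that for $w$ of mean zero and $c\in\R$,
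\begin{equation}\label{e:lin}
\|w\|_{2,-1/2}+|c|\leq A\|\Delta w-c\|_{0,-5/2},
\end{equation}
with $A$ independent of $t$. Integration bounds $|c|$, because $\int\varrho^{-5/2}\tilde\omega_t^3\leq A$. By the Schauder estimates, it then suffices to bound $\sup\varrho^{1/2}|w|$ by $A\|\Delta w\|_{0,-5/2}$.

Suppose that this fails along a sequence $t\to0$. Normalize so that $\sup\varrho^{1/2}|w|=1$, and rescale by the value of $\varrho$ at a maximum point. In the limit we obtain a non-zero harmonic function $w_\infty$ on one of three spaces.
\begin{itemize}
\item On $W$, with $|w_\infty|\leq R^{-1/2}$. This contradicts the maximum principle.
\item On $C\setminus\{0\}$, with $|w_\infty|\leq r^{-1/2}$. Comparison with the harmonic functions $a(1+r^{-4})$, as $a\to0$, gives $w_\infty=0$.
\item On $X_0\setminus\{p\}$, with $|w_\infty|\leq\varrho^{-1/2}$ and mean zero. Let $\chi_a$ cut off the region $\{r\leq a\}$ at scale $a$. Then $\int\chi_a^2|\nabla w_\infty|^2\leq4\int w_\infty^2|\nabla\chi_a|^2\leq Aa^3$. So $w_\infty$ is constant, and hence zero.
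\end{itemize}
This proves \eqref{e:lin}.

\emph{Step 3: The nonlinear equation.} We solve $(\tilde\omega_t+dd^cw)^3=e^{f_t+c}\tilde\omega_t^3$, that is,
\[
\Delta w-c=f_t-Q(w),\qquad Q(w)=\log\frac{(\tilde\omega_t+dd^cw)^3}{\tilde\omega_t^3}-\Delta w.
\]
Since $\varrho\geq\epsilon/A$, we have $|dd^cw|\leq A\epsilon^{-5/2}\|w\|_{2,-1/2}$. Therefore, when the norms of $w$ and $w'$ are much smaller than $\epsilon^{5/2}$,
\[
\|Q(w)-Q(w')\|_{0,-5/2}\leq A\epsilon^{-5/2}\big(\|w\|_{2,-1/2}+\|w'\|_{2,-1/2}\big)\|w-w'\|_{2,-1/2}.
\]
The map $(w,c)\mapsto\Delta w-c$ is invertible. By \eqref{e:err} and \eqref{e:lin}, the contraction principle gives a solution $(w,c_t)$ with $\|w\|_{2,-1/2}+|c_t|\leq A\epsilon^{5/2+\eta}$. By Calabi's uniqueness theorem, $\omega_t=\tilde\omega_t+dd^cw$.

On compact subsets of $W$ we have $\epsilon^{-2}\kappa_t^*\tilde\omega_t=\omega_W$, and $w_t:=\epsilon^{-2}w\circ\kappa_t$ is $O(\epsilon^\eta)$ in $C^{2,1/2}$. Also $\gamma_t=\gamma\circ\kappa_t+c_t/2\to0$. Elliptic regularity at scale $\varrho$ gives the higher derivative bounds.
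\end{proof}

\section{Theorem \ref{thmB}}\label{s:B}

We prove (a) in Section \ref{ss:a} and (b) in Section \ref{ss:b}. Set $\alpha_t=\kappa_{t*}[N]$, and fix a relatively compact neighbourhood $U$ of $N$ in $W$.

\subsection{Existence}\label{ss:a}
Suppose that (a) fails along a sequence $t_k\to0$. Pass to a subsequence such that $(w_{t_k},\gamma_{t_k})$ has $C^k(\overline U)$-norm at most $e^{-k^2}$. Choose bump functions $\chi_k$ on $\R$ with $\chi_k(1/k)=1$, with disjoint supports, and with each derivative bounded polynomially in $k$. Then
\[
(w^\tau,\gamma^\tau)=\sum_k\chi_k(\tau)(w_{t_k},\gamma_{t_k})
\]
is smooth in $\tau$ and vanishes at $\tau=0$. For small $\tau$, the pairs $(\omega_W+dd^cw^\tau,e^{\gamma^\tau}\Omega_W)$ form a smooth family of almost Calabi--Yau structures on $U$. Their K\"ahler forms are exact. Since $\int_N\Omega_W\neq0$, we can adjust the phases smoothly so that the integrals over $N$ are real.

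Proposition \ref{p:N} and Theorem \ref{t:joyce} give a special Lagrangian of Harvey--Lawson type at $\tau=1/k$, for all large $k$. Its image under $\kappa_{t_k}$ is special Lagrangian for $\omega_{t_k}$ and represents $\alpha_{t_k}$. This is a contradiction, so (a) holds for $\omega_t$ when $t$ is small.

Every multiple of $[\omega_t]$ vanishes on $\kappa_t(U)$. A second application of Theorem \ref{t:joyce}, now on $X_t$, extends (a) to the nearby deformations in the statement.

\subsection{Area-minimizers}\label{ss:b}
By (a), every area-minimizer in $\alpha_t$ is calibrated. Suppose that (b) fails. Then there are $t_k\to0$, Calabi--Yau structures as close as we please to that of $X_{t_k}$ and with proportional K\"ahler class, and calibrated cycles $S_k\in\alpha_{t_k}$ that are not of Harvey--Lawson type with multiplicity one.

We choose these structures so close that they have bounded geometry at scale $\varrho$, and converge to that of $W$ after the rescaling of Theorem \ref{t:bubble}. Their K\"ahler forms are exact on $U$.

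\emph{Step 1: Convergence to $N$.} The mass of $S_k$ is $(\operatorname{Vol}(N)+o(1))\epsilon_k^3$. By monotonicity, it is at least $\varrho(y)^3/A$ for each $y$ in the support. So $\varrho\leq A\epsilon_k$ on $S_k$. After rescaling, we may regard the $S_k$ as cycles in a fixed compact subset of $W$.

A subsequence converges to a calibrated cycle of mass $\operatorname{Vol}(N)$. By Proposition \ref{p:unique}, the limit is $N$ with multiplicity one. By Allard's theorem, the convergence is smooth away from the singular point of $N$.

\emph{Step 2: The scale of the singularity.} Use coordinates centred at the singular point in which $\omega_W$ is standard at $0$. For a cycle $S$, let $D(S)$ be the bounded-Lipschitz distance on the ball $B_4$ from the mass measure of $S$ to the set of mass measures of Harvey--Lawson cones.

By Allard's theorem and Theorem \ref{t:cone}(i), there is $\delta>0$ with the following property. Suppose that the ambient structure is $\delta$-close to the standard one and that $S$ is a special Lagrangian cycle with $D(S)\leq\delta$. Then on $B_2\setminus B_{1/2}$, the cycle $S$ is a small smooth graph of multiplicity one over a Harvey--Lawson cone. If moreover $S$ is a cone and the ambient structure is constant, then $S$ is a Harvey--Lawson cone for that structure.

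Fix $r_0$ so small that the rescaled ambient structures below are $\delta$-close to the standard one, and that $D(N/r)<\delta/2$ for all $r\leq r_0$. For $|y|\leq r_0$, set $d_k(y,r)=D((S_k-y)/r)$. Let $\rho_k(y)$ be the least $r\in[0,r_0]$ such that $d_k(y,\cdot)\leq\delta$ on $(r,r_0]$.

The function $\rho_k$ is lower semicontinuous. Let $y_k$ minimize it, and set $r_k=\rho_k(y_k)$. Step 1 gives $r_k\leq\rho_k(0)\to0$. It also gives $y_k\to0$, since $N$ is smooth or empty near every other point.

Let $B$ be a ball about $y_k$ of radius at least $2r_k$ and at most $r_0$. Outside $B$, the cycle $S_k$ is a smooth solid torus of multiplicity one. Its meridian is generic, by Proposition \ref{p:N} and because $S_k$ is a small graph over a Harvey--Lawson cone at each scale between $r_k$ and $r_0$.

If $r_k=0$, the tangent cones of $S_k$ at $y_k$ are multiplicity-one Harvey--Lawson cones. Then $S_k$ is of Harvey--Lawson type by Theorem \ref{t:cone}(ii), contrary to assumption. Hence $r_k>0$.

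\emph{Step 3: The bubble.} A subsequence of $(S_k-y_k)/r_k$ converges to a special Lagrangian cycle $L$ in $\C^3$ with $D(L/r)\leq\delta$ for all $r\geq1$. Its tangent cones at infinity are thus Harvey--Lawson cones. By Theorem \ref{t:cone}(iii), after a unitary transformation, $L$ is a translate of some $L_j^a$ or of $\HL$.

Suppose that $L$ is a translate of $L^a_j$. The meridian of $S_k$ bounds a Lagrangian disc in $U$, on which the K\"ahler form has a primitive. The period of this primitive over the meridian is therefore zero. Near $y_k$ we may replace it by the radial primitive centred at $y_k$, as the two differ by an exact form. In the limit, a generic class on $L$ has zero Liouville period. This contradicts Lemma \ref{l:flux}.

Suppose instead that $L$ is a cone with vertex $b$, and set $y_k'=y_k+r_kb$. We claim that $\rho_k(y_k')\leq r_k/2$ for large $k$, which contradicts the choice of $y_k$. If not, then along a subsequence there are $r_k'\in[r_k/2,r_0]$ with $d_k(y_k',r_k')>\delta$. After passing to a further subsequence, one of three cases occurs.
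\begin{itemize}
\item The ratio $r'_k/r_k$ is bounded. Then $d_k(y_k',r_k')\to0$, by convergence to $L$.
\item The radii $r_k'$ are bounded below. Then $\limsup d_k(y_k',r_k')\leq\delta/2$, by convergence to $N$.
\item We have $r_k\ll r_k'\ll1$. By monotonicity, the density ratios of $S_k$ at such scales lie, up to $o(1)$, between the density of $L$ and that of $N$ at $0$. These two densities are equal, so any limit of $(S_k-y'_k)/r_k'$ is a cone. This cone is also a limit of $(S_k-y_k)/r_k'$, so it has $D\leq\delta$ and is a Harvey--Lawson cone. Again $d_k(y_k',r_k')\to0$.
\end{itemize}
Each case is impossible. This proves the claim and completes the proof of Theorem \ref{thmB}.\qed

\section{Theorem \ref{thmA}}\label{s:A}

We construct a transverse smoothing in Section \ref{ss:ex}, compute its topology in Section \ref{ss:top}, and conclude in Section \ref{ss:end}. Take
\[
\Tcal=\Conv\{(0,0),(1,0),(0,1)\},\qquad\Lcal=\Conv\{(0,0),(1,1)\}.
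\]
Then $C$ is the anticanonical cone over the del Pezzo surface of degree $7$. This is the irregular cone whose smoothing was studied in \cite{CH15}.

Let $V\subset\Pbb^8$ be the blow-up of $\Pbb^3$ at a point, embedded by the quadrics through that point. Let $H$ be the hyperplane class, so that $K_V=-2H$. Then $\Wcal$ is the affine cone over $V$, and $s$ is a linear form. Indeed, write $v_1,v_2,v_3$ for the generators over $\Tcal$, with $v_1$ over the origin, and $u_1,u_2$ for those over $\Lcal$, with $u_2$ over $(1,1)$. For $n=(1,1,1,1)$, we have $v_1+u_2=n$ and $v_2+v_3+u_1=n+v_1$. So the star subdivision at $n$ is the total space of $\Ocal_V(-H)$, and $z_0,z_1$ have degree one.

\subsection{A family of threefolds of degree $23$}\label{ss:ex}
The ideal of $V$ is generated by $14$ quadrics with linear syzygies, as is that of its curve section, an elliptic normal curve of degree $7$. Let $Y'\subset\Pbb^8$ be the intersection of four general quadrics containing $V$. It is smooth away from $V$, and $K_{Y'}=-H$.

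The differentials of these quadrics are four general sections of the globally generated rank-five bundle $N^*_{V/\Pbb^8}(2)$. They have rank at least three everywhere, and drop to rank three transversally along a smooth curve $\Gamma\subset V$. Thus $Y'$ is smooth away from $\Gamma$. Near a point of $\Gamma$, after eliminating three normal coordinates,
\[
Y'=\{b_1x_1+b_2x_2=0\}\times\C,\qquad V=\{x_1=x_2=0\}.
\]
Let $\tilde Y=\operatorname{Proj}\bigoplus_{m\geq0}\Ocal_{Y'}(mV)$, which is locally the blow-up of the ideal $(x_1,b_2)$. This is a smooth projective small resolution of $Y'$. The strict transform $E$ of $V$ is isomorphic to $V$ and has intersection number $1$ with each exceptional curve. By adjunction, $E|_E=-H$.

Kawamata--Viehweg vanishing gives $H^1(\tilde Y,H)=0$. So $\Ocal(H+E)$ has a section $S$ that vanishes nowhere on $E$, and $|H+E|$ is free. The divisor $H+E$ has positive degree on every curve not contained in $E$. It therefore defines a contraction $\tilde Y\to Y$ of $E$ to a point $p$, which is an isomorphism elsewhere. It descends to the ample Cartier divisor $-K_Y$, of degree $16+7=23$.

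Let $\ell$ be a general section of $H$, and let $s_E$ be the section defining $E$. Set
\[
X_t=\{\ell s_E=tS\}\subset Y,
\]
embedded in projective space by a multiple of $-K_Y$.

\begin{lemma}\label{l:transverse}
The family $(X_t)$ is a transverse smoothing.
\end{lemma}

\begin{proof}
The divisor $\{\ell=0\}\subset\tilde Y$ is smooth. It meets $E$ transversally in a del Pezzo surface of degree $7$, whose normal bundle in $\{\ell=0\}$ is its canonical bundle.

By Grauert's criterion \cite[\S4]{Gra62}, a smooth compact divisor $Z$ with ample conormal bundle $M$ has a neighbourhood isomorphic to one of the zero section of $M^{-1}$, provided that $H^1(Z,M^k)=H^1(Z,T_Z\otimes M^k)=0$ for all $k\geq1$. Both $V$ and the del Pezzo surface are toric and Fano, so these groups vanish by Bott vanishing.

Hence $(Y,p)\cong(\Wcal,0)$. In particular, $Y$ is Cohen--Macaulay, so $X_0$ is normal, and $(X_0,p)\cong(C,0)$. The point $p$ is the only singularity of $X_0$. The relative canonical sheaf is trivial by adjunction.

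By versality, the total space of the family is $\{s=\sigma(t)\}\subset\Wcal\times\D$ near $p$. If $\sigma'(0)=0$, its tangent cone is $C\times\C$, which has a line of singularities. But the total space is isomorphic to $Y$ near $p$, and the tangent cone of $Y$ is $\Wcal$, which has an isolated singularity. So $\sigma'(0)\neq0$.
\end{proof}

\subsection{Topology}\label{ss:top}

\begin{lemma}\label{l:top}
For small $t\ne0$, the threefold $X_t$ is simply connected and $b_2(X_t)=1$.
\end{lemma}

\begin{proof}
We use two facts. First, removing a subvariety of codimension at least two from a smooth variety changes neither $\pi_1$ nor $\pi_2$. Second, let $f:Z\to\Pbb^m$ be a morphism with finite fibres from a smooth connected variety, and let $\Pi$ be a general linear subspace of codimension $c$. Then $\pi_i(Z,f^{-1}\Pi)=0$ for $i\leq\dim Z-c$ \cite[Part II, \S1.2]{GM88}.

The variety $V$ is a projection of the second Veronese embedding of $\Pbb^3$, so its secant variety has dimension at most $6$. Put $Z=\Pbb^8\setminus\Sec V$. Then $\pi_1(Z)=1$ and $\pi_2(Z)=\Z$.

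The quadrics through $V$ define a morphism $f:Z\to\Pbb^{13}$. It is injective, by an argument from \cite{HKS}. Suppose that $f(a)=f(b)$ with $a\neq b$, and choose a basis $q_0,\dots,q_{13}$ of quadrics such that $q_1,\dots,q_{13}$ vanish at $a$ and $b$. In every linear syzygy, the coefficient of $q_0$ vanishes at $a$ and $b$, and hence on the line $ab$. The Koszul relations are combinations of linear syzygies, so $q_1,\dots,q_{13}$ vanish on this line. The line then meets $V$ in the length-two scheme $\{q_0=0\}$. This contradicts $a\notin\Sec V$.

It follows that $Y'\cap Z$ has $\pi_1=1$ and $\pi_2=\Z$. By Bertini's theorem, its complement in $Y'\setminus V$ has dimension at most two. So does the complement of $Y'\setminus V$ in $\tilde Y\setminus E=Y\setminus\{p\}$. Therefore $Y\setminus\{p\}$ has $\pi_1=1$ and $\pi_2=\Z$.

The morphism defined by $|-K_Y|$ has finite fibres, so a general member of $|-K_Y|$ has the same $\pi_1$ and $\pi_2$. Each $X_t$ with $t\neq0$ small is smooth and avoids $p$, so it is diffeomorphic to a general member.
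\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{ss:end}
By Lemma \ref{l:transverse}, Theorem \ref{thmB} applies. Fix a small $t\neq0$, and set $X=X_t$ and $\alpha=\alpha_t$. By Lemma \ref{l:top} and the Beauville--Bogomolov decomposition, every Calabi--Yau metric on $X$ has holonomy $\mathrm{SU}(3)$.

The complex deformations of $X$ are unobstructed, by the Bogomolov--Tian--Todorov theorem. Together with the K\"ahler class, they parametrize a smooth family of Calabi--Yau structures. Every Ricci-flat metric near that of $\omega_t$ is the pullback of a nearby member of this family by a diffeomorphism close to the identity \cite{Koi83,DWW}. Since $b_2(X)=1$, all K\"ahler classes in the family are proportional to $[\omega_t]$. Theorem \ref{thmB} now gives (a) and (b) on a neighbourhood $\mathcal U$ of the metric of $\omega_t$.

Finally, a smooth immersed special Lagrangian in $\alpha$ would be an area-minimizing cycle all of whose tangent cones are unions of planes. This is excluded by (b).\qed

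\end{document}
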